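\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fq}{\mathfrak q}
\newcommand{\oa}{{\bar 0}}
\newcommand{\ob}{{\bar 1}}
\newcommand{\mC}{\mathbb C}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
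\newcommand{\mO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\LAnn}{LAnn}
\DeclareMathOperator{\RAnn}{RAnn}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Real}{Re}

\title{Primitive ideals for classical Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We complete the classification of primitive ideals for the simple classical Lie superalgebras, by determining when two simple highest weight modules have the same annihilator. For an arbitrary classical Lie superalgebra we reduce this question to Levi subalgebras, one for each simple ideal of the even part. For the orthosymplectic and exceptional Lie superalgebras this gives a criterion in terms of odd reflections and the known primitive ideals for Lie algebras and $\mf{osp}(1|2n)$. For the queer Lie superalgebra we prove a Robinson--Schensted theorem: the primitive ideals are labelled by families of semistandard, orthogonal and symplectic tableaux. We also determine the associated varieties. The results hold for all highest weights.
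\end{abstract}

\maketitle

\section*{Introduction}

The simple modules over an enveloping algebra are in general too numerous to be listed, and one classifies their annihilators instead. For a complex semisimple Lie algebra this was done in two steps. Duflo \cite{Du} proved that every primitive ideal is the annihilator $J(\la)$ of a simple highest weight module $L(\la)$. The fibres of the map $\la\mapsto J(\la)$ were then found by Joseph \cite{Jo78} in type $A$, where they are given by the Robinson--Schensted correspondence, and by Barbasch and Vogan \cite{BV} in the other types.

For the simple classical Lie superalgebras, Musson \cite{Mu92} took the first step in 1992. The second step was taken by Letzter \cite{Let} for type I, by Musson \cite{Mu97} for $\mf{osp}(1|2n)$, and by Mazorchuk \cite{Ma} for $\fq(2)$. This leaves $\mf{osp}(M|2n)$ with $M\ge3$, the three exceptional Lie superalgebras, and the queer series. For the basic ones among these, strongly typical weights are covered by Gorelik's equivalences \cite{Go}. Coulembier and Mazorchuk \cite{CMa} treated generic weights, and obtained many equalities and inclusions from deformed actions of the Weyl group. Coulembier \cite{Co} and Chen and Coulembier \cite{CC} then described the inclusion order through the composition factors of twisted simple modules. That description determines the fibres in principle, but it takes the irreducible characters in category $\cO$ as input. To our knowledge, no explicit description of the fibres has been given in the remaining cases.

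Our starting point is the work of Chen, Cheng and Coulembier \cite{CCC}. For each simple classical Lie superalgebra, they list the integral weights $\la$ for which the projective cover of $L(\la)$ is injective. These are the weights for which the associated variety of $J(\la)$ is the whole nilpotent cone. Their lists are found without any characters, by testing $L(\la)$ on small Levi subalgebras belonging to different Borel subalgebras. We show that Levi subalgebras control the primitive ideal itself, for every nilpotent orbit and every weight.

There are two main results. The first, Theorem~\ref{ThmLevi}, concerns an arbitrary classical Lie superalgebra $\fg$. Write $[\fg_\oa,\fg_\oa]=\fs_1\oplus\cdots\oplus\fs_r$ as a sum of ideals, and choose parabolic subalgebras $\fl_i\oplus\fu_i^+$ with $\fs_i\subset\fl_i$. Then two simple modules $L,L'$ in $\cO$ have the same annihilator if and only if there are simple modules $L=L_0,L_1,\dots,L_r=L'$ in $\cO$ with
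$$\Ann_{U(\fl_i)}L_{i-1}^{\fu_i^+}\;=\;\Ann_{U(\fl_i)}L_{i}^{\fu_i^+},\qquad 1\le i\le r.$$
Sufficiency is well known, cf.~\cite{CMa}, and the new statement is necessity. For the orthosymplectic and exceptional Lie superalgebras one can take $r=2$, with Levi subalgebras whose primitive ideals are known, and this solves the problem for them. The fibres need not look like those for $\fg_\oa$, as we show for $\mf{osp}(5|4)$.

The second main result, Theorem~\ref{ThmQ}, is the analogue for $\fq(n)$ of Joseph's theorem. Regard $\la\in\mC^n$ as a word. Then $J(\la)=J(\la')$ if and only if $\la$ and $\la'$ are related by an explicit list of quadratic and cubic relations. For words in integers, respectively in half-integers, these are Lecouvey's plactic relations \cite{Le02,Le03} of type $B$, respectively $C$, in infinite rank. Hence the primitive ideals are labelled by Kashiwara--Nakashima tableaux \cite{KN}, and the shape of the tableau gives the associated variety. The relevance of types $B$ and $C$ to $\fq(n)$ was discovered in \cite{Br,CKW}, and crystals were applied to primitive ideals for $\mf{gl}(m|n)$ in \cite{CMu}.

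The proofs use the Harish-Chandra bimodules of \cite{CC}, which have a left action of $\fg$ and a right action of a Lie algebra. The main new step is a Perron--Frobenius argument. It shows that translation on the right by $\fs_i$-modules can be undone by $\fs_i$-modules, as long as the left annihilator does not change. The application of Perron--Frobenius theory to cells is an idea we take from Kildetoft and Mazorchuk \cite{KM}. We classify the primitive ideals as a set, and do not improve on \cite{Co,CC} for strict inclusions.

Section~\ref{SecPrel} collects the facts we need on primitive ideals and bimodules. In Section~\ref{SecLevi} we prove the reduction to Levi subalgebras, and in Section~\ref{SecBasic} we apply it to the simple classical Lie superalgebras outside the queer series. Section~\ref{SecQ} treats the queer series.

\section{Preliminaries}\label{SecPrel}

We work over $\mC$. Modules, submodules and ideals for Lie superalgebras are $\mZ_2$-graded. A primitive ideal is the annihilator of a simple module. The parity shift does not affect annihilators, so we do not distinguish a simple object from its parity shift, also when counting composition factors. Our general reference for Lie algebras is \cite{Ja}.

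\subsection{Classical Lie superalgebras}
Let $\fg$ be a {\bf classical} Lie superalgebra, so $\fg$ is finite dimensional and is a semisimple module over $\fg_\oa$. We set $U=U(\fg)$ and write $\fg_\oa=\fz\oplus\fs$, with $\fz$ the centre of $\fg_\oa$ and $\fs$ semisimple. We fix Cartan and Borel subalgebras $\fh_\oa\subset\fb_\oa\subset\fg_\oa$ and set $\ft=\fh_\oa\cap\fs$. The root and weight lattices of $\fs$ are $Q\subset\Lambda\subset\ft^\ast$.

Category $\cO$ consists of the $\fg$-modules which restrict to the BGG category of $\fg_\oa$. The functors $\Ind$ and $\Coind$ from $\fg_\oa$ to $\fg$ preserve the BGG categories. After restriction to $\fg_\oa$, they are given by tensoring with the exterior algebra of $\fg_\ob$ and with its dual. We denote the set of simple objects in $\cO$ by $\Irr\cO$, and set $J(L)=\Ann_UL$.

\subsection{Primitive ideals and nilpotent orbits}
For a module $M$ over a semisimple Lie algebra, let $\cV(M)$ be the associated variety of its annihilator. Its dimension is the Gelfand--Kirillov dimension of the enveloping algebra modulo that annihilator. The variety can only shrink on passing to a subquotient of $M$, and it is unchanged by tensoring with a non-zero finite dimensional module. If $M$ is simple, it is the closure of a nilpotent orbit \cite{Jo85}. If $M$ is in the BGG category, then $\dim\cV(M)=2\GK M$.

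\begin{lem}\label{LemOrbit}
Let $L\in\Irr\cO$, regarded as an $\fs$-module.
\begin{enumerate}[(i)]
\item The variety $\cV(L)$ is the closure of a nilpotent orbit $\mO(L)$, and $\GK U/J(L)=\dim\mO(L)=2\GK L$.
\item Let $\fs=\fs_1\oplus\cdots\oplus\fs_r$ be a sum of ideals and let $M_i\subset L$ be non-zero finitely generated $\fs_i$-submodules. Then $\cV(L)=\cV(M_1)\times\cdots\times\cV(M_r)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mf a$ be an ideal of $\fs$, and let $M,M'\subset L$ be non-zero finitely generated $\mf a$-submodules. Since $L=UM$, we have $M'\subset FM$ for some finite dimensional $\mathrm{ad}\,\mf a$-stable subspace $F\subset U$. Hence $\cV(M')\subset\cV(M)$, and by symmetry the two are equal. We can therefore compute all the varieties in a simple $\fs$-submodule of $L$. Such a submodule is an outer tensor product of simple highest weight $\fs_i$-modules. This proves (ii) and the first claim in (i). The dimension formula follows because $U/J(L)$ is a finitely generated module over the image of $U(\fs)$.
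\end{proof}

Part (ii) of the next lemma is Musson's theorem \cite{Mu92}. We include the short argument, since we do not assume that $\fg$ is simple.

\begin{lem}\label{LemPrim}
\begin{enumerate}[(i)]
\item If $J\subsetneq J'$ are ideals of $U$ and $J$ is prime in the graded sense, then $\GK U/J'<\GK U/J$.
\item The map $L\mapsto J(L)$ from $\Irr\cO$ to $\Prim U$ is surjective with finite fibres.
\end{enumerate}
\end{lem}
\begin{proof}
The nilradical of the noetherian algebra $U/J$ and the annihilator of $J'/J$ are graded, so they vanish. By Goldie's theorem $J'/J$ contains a regular element, and (i) follows from \cite[Proposition~3.15]{KL}.

Let $S$ be a simple module with annihilator $J$, and let $M$ be a simple $\fg_\oa$-quotient of $S$, with annihilator $I$. By \cite{Du}, $I$ is also the annihilator of a simple highest weight module $M'$. We have $S\subset\Coind M$, and the annihilator of $\Coind M$ depends only on $I$. So $J$ contains the annihilator of $\Coind M'$. Being prime, it contains $J(L)$ for a composition factor $L$ of $\Coind M'$. Now
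$$\GK U/J(L)\le\GK U(\fg_\oa)/I\le\GK U/J,$$
so $J=J(L)$ by (i).

The ideal $J(L)$ meets the centre of $U(\fg_\oa)$ in finite codimension. So only finitely many simple $\fg_\oa$-modules occur as submodules of the members of its fibre. Each member is a quotient of a module induced from one of these, and the induced modules have finite length.
\end{proof}

\subsection{Parabolic decompositions}
As in \cite[\S1.4]{CCC}, an element $H\in\fh_\oa$ defines a {\bf parabolic decomposition} $\fg=\fu^-\oplus\fl\oplus\fu^+$, according to the sign of the real parts of the eigenvalues of $\mathrm{ad}\,H$. We always assume that $\fb_\oa\subset\fl\oplus\fu^+$. If $H$ acts semisimply on a module $M$ and $a\in\mR$, we write $M_a$ for the sum of the eigenspaces whose eigenvalue has real part $a$.

For $L\in\Irr\cO$ there is a largest $a$ with $L_a\ne0$. By the PBW theorem, this $L_a$ is a simple $\fl$-module and equals $L^{\fu^+}$. The following lemma is standard.

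\begin{lem}\label{LemInd}
Let $L,L'\in\Irr\cO$. If $\Ann_{U(\fl)}L^{\fu^+}\subset\Ann_{U(\fl)}(L')^{\fu^+}$, then $J(L)\subset J(L')$.
\end{lem}
\begin{proof}
Let $\pi:U\to U(\fl)$ be the projection along $\fu^-U+U\fu^+$, and set $T=L^{\fu^+}$. We have $L=T\oplus\fu^-L$, and for $t\in T$ the component of $xt$ in $T$ is $\pi(x)t$. For homogeneous $x\in U$, the submodule $UxUT=UxL$ is either $0$ or $L$. Hence $x\in J(L)$ if and only if $\pi(UxU)\subset\Ann_{U(\fl)}T$.
\end{proof}

\subsection{Harish-Chandra bimodules}\label{SecHC}
A Harish-Chandra bimodule for $\fs$ is a finitely generated $U(\fs)$-bimodule with locally finite adjoint action. Let $\mu\in\ft^\ast$ be regular and dominant for the dot action. Let $\Delta(\mu)$ be the Verma module for $\fs$, with central character $\chi_\mu$. We write $\cL(\Delta(\mu),M)$ for the locally finite part of $\Hom_\mC(\Delta(\mu),M)$. We use the following theorem of Bernstein and Gelfand, see \cite[Theorem~5.9]{BG} or \cite[Kapitel~6]{Ja}.

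\begin{thm}\label{ThmBG}
The functor $-\otimes_{U(\fs)}\Delta(\mu)$ is an equivalence from the Harish-Chandra bimodules annihilated on the right by $\ker\chi_\mu$ to the modules in the BGG category of $\fs$ with weights in $\mu+\Lambda$. Its inverse is $\cL(\Delta(\mu),-)$.
\end{thm}

Let $\cH$ be the category of $U$-$U(\fs)$-bimodules which restrict to Harish-Chandra bimodules of finite length for $\fs$, and on which $\fz$ acts semisimply. Let $\cH_\mu$ consist of the objects annihilated on the right by $\ker\chi_\mu$. Let $\cO_\mu\subset\cO$ consist of the modules with $\ft$-weights in $\mu+\Lambda$. The functors in Theorem~\ref{ThmBG}, and their unit and counit, respect a left action of $U$. As in \cite{CC}, they therefore give an equivalence $\cH_\mu\simeq\cO_\mu$. The left annihilator of a bimodule is the annihilator of the corresponding module. Every $L\in\Irr\cO$ lies in some $\cO_\mu$.

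The two annihilators of a simple bimodule are prime. By \cite[Kapitel~10]{Ja}, every $Y\in\cH$ satisfies
\begin{equation}\label{EqLR}
\GK U/\LAnn Y\;=\;\GK U(\fs)/\RAnn Y.
\end{equation}

For a finite dimensional $\fs$-module $E$ we have the exact endofunctor $Y\mapsto Y\otimes E$ of $\cH$, where
$$u(y\otimes e)=uy\otimes e,\qquad (y\otimes e)x=yx\otimes e-y\otimes xe,\qquad u\in U,\ x\in\fs.$$
The next lemma is due to Vogan \cite{Vo} for Lie algebras. See \cite{Co,CC} for Lie superalgebras.

\begin{lem}\label{LemVogan}
Let $Y,Y'\in\cH$ be simple. Then $\LAnn Y\subset\LAnn Y'$ if and only if $Y'$ is a composition factor of $Y\otimes E$ for some simple finite dimensional $\fs$-module $E$.
\end{lem}
\begin{proof}
The condition is clearly sufficient. Conversely, set $J=\LAnn Y$. Choose finite dimensional graded $\mathrm{ad}\,\fs$-stable subspaces $V\subset Y$ and $V'\subset Y'$ with $Y=VU(\fs)$ and $Y'=UV'$. For dual bases $\{v_j\}$ of $V$ and $\{v_j^\ast\}$ of $V^\ast$, the map $u\mapsto\sum_juv_j\otimes v_j^\ast$ is an embedding of bimodules $U/J\hookrightarrow Y\otimes V^\ast$. If $JY'=0$, multiplication is a surjection of bimodules $(U/J)\otimes V'\to Y'$. So $Y'$ is a subquotient of $Y\otimes V^\ast\otimes V'$.
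\end{proof}

\section{Reduction to Levi subalgebras}\label{SecLevi}

\subsection{The general statement}
In this section $\fg$ is an arbitrary classical Lie superalgebra. Fix a decomposition $\fs=\fs_1\oplus\cdots\oplus\fs_r$ into ideals, which need not be simple. For each $i$ fix a parabolic decomposition
$$\fg=\fu_i^-\oplus\fl_i\oplus\fu_i^+\qquad\text{with}\qquad\fs_i\subset\fl_i.$$
The parabolic subalgebras all contain $\fb_\oa$, but they need not contain a common Borel subalgebra of $\fg$. For $L\in\Irr\cO$ we set
$$P_i(L)\;=\;\Ann_{U(\fl_i)}L^{\fu_i^+}\;\in\;\Prim U(\fl_i).$$

\begin{thm}\label{ThmLevi}
For $L,L'\in\Irr\cO$ the following are equivalent.
\begin{enumerate}[(i)]
\item $J(L)=J(L')$.
\item There exist $L=L_0,L_1,\dots,L_r=L'$ in $\Irr\cO$ such that $P_i(L_{i-1})=P_i(L_i)$ for $1\le i\le r$.
\end{enumerate}
\end{thm}

\subsection{Proof of the theorem}
The proof rests on two lemmas.

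\begin{lem}\label{LemPF}
Let $m_1,\dots,m_r$ be commuting matrices with non-negative real entries, with rows and columns indexed by a finite set $C$. Assume that all entries of their product are positive. If $m_i(z',z)>0$, then $m_i^k(z,z')>0$ for some $k\ge0$.
\end{lem}
\begin{proof}
By Perron's theorem, the product has an eigenvalue whose left and right eigenspaces are lines, spanned by vectors $u$ and $v$ with positive entries. The matrix $m_i$ preserves both lines. Hence $um_i=cu$ and $m_iv=cv$, with the same scalar $c$ because $uv>0$.

Whenever $m_i(y',y)>0$, draw an arrow $y\to y'$ of weight $u(y')m_i(y',y)v(y)$. The arrows starting at $y$ have total weight $cu(y)v(y)$, and so do the arrows ending at $y$. Consequently, for every $D\subset C$, the arrows leaving $D$ and the arrows entering $D$ have the same total weight. Let $D$ be the set of vertices that can be reached from $z'$. No arrow leaves $D$, so no arrow enters it. As there is an arrow $z\to z'$, we find $z\in D$.
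\end{proof}

We write $\nu=(\nu_1,\dots,\nu_r)$ for the components of $\nu\in\ft^\ast$, and we regard $\fs_i$-modules as $\fs$-modules by inflation.

\begin{lem}\label{LemTop}
Let $\nu,\nu'$ be regular dominant weights which agree outside the $i$-th component. Let $Y\in\cH_\nu$ and $Y'\in\cH_{\nu'}$ be simple, and set $L=Y\otimes_{U(\fs)}\Delta(\nu)$ and $L'=Y'\otimes_{U(\fs)}\Delta(\nu')$. Assume that each of $Y,Y'$ is a composition factor of the other one tensored with a finite dimensional $\fs_i$-module. Then $P_i(L)=P_i(L')$.
\end{lem}
\begin{proof}
Write $\fs=\fs_i\oplus\mf a$. Then $\Delta(\nu)=\Delta(\nu_i)\boxtimes\Delta_{\mf a}$ and $\Delta(\nu')=\Delta(\nu'_i)\boxtimes\Delta_{\mf a}$ for one Verma module $\Delta_{\mf a}$ of $\mf a$. Let $H$ define the $i$-th parabolic decomposition. As $\fs_i\subset\fl_i$, the component of $H$ in $\fs_i$ takes purely imaginary values on the roots of $\fs_i$, and hence on all roots of $\fg$. We can remove this component without changing the decomposition, so we assume that $H\in\fz\oplus\mf a$.

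Consider the $U$-$U(\fs_i)$-bimodules
$$N=Y\otimes_{U(\mf a)}\Delta_{\mf a}\qquad\text{and}\qquad N'=Y'\otimes_{U(\mf a)}\Delta_{\mf a}.$$
An element $x\in\ft\cap\mf a$ acts on them by $x(y\otimes v)=[x,y]\otimes v+y\otimes xv$. So $H$ acts semisimply on both from the left. We have $L=N\otimes_{U(\fs_i)}\Delta(\nu_i)$, and hence $L_a=N_a\otimes_{U(\fs_i)}\Delta(\nu_i)$ for $a\in\mR$.

As a $U(\fs_i)$-bimodule, $N$ is a directed union of Harish-Chandra bimodules annihilated on the right by $\ker\chi_{\nu_i}$. By Theorem~\ref{ThmBG} for $\fs_i$, the natural map $N\to\Hom_\mC(\Delta(\nu_i),L)$ is therefore injective. The same applies to $N'$, and we obtain equalities of left ideals
\begin{equation}\label{EqNL}
\Ann_UL_a=\Ann_UN_a,\qquad\Ann_UL'_a=\Ann_UN'_a.
\end{equation}

Let $Y'$ be a subquotient of $Y\otimes E$, with $E$ an $\fs_i$-module. As $U(\mf a)$-bimodules, the subquotients of $Y\otimes E$ are directed unions of Harish-Chandra bimodules with the right central character of $\Delta_{\mf a}$. By Theorem~\ref{ThmBG} for $\mf a$, the functor $-\otimes_{U(\mf a)}\Delta_{\mf a}$ is exact on them. Thus $N'$ is a subquotient of $N\otimes E$. As a left $U$-module, $N\otimes E$ is a direct sum of copies of $N$. This gives $\Ann_UN_a\subset\Ann_UN'_a$.

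By symmetry and \eqref{EqNL}, we have $\Ann_UL_a=\Ann_UL'_a$ for all $a$. In particular $L_a\ne0$ if and only if $L'_a\ne0$. Taking the largest such $a$ and intersecting the annihilators with $U(\fl_i)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmLevi}]
That (ii) implies (i) follows from Lemma~\ref{LemInd}.

Assume that $J(L)=J(L')=J$. Choose regular dominant $\mu,\mu'$ with $L\in\cO_\mu$ and $L'\in\cO_{\mu'}$, and let $Y\in\cH_\mu$ and $Y'\in\cH_{\mu'}$ be the corresponding simple bimodules. Let $\Omega$ be the set of weights $\nu$ with $\nu_i\in\{\mu_i,\mu_i'\}$ for all $i$. These weights are regular and dominant. Let $\cH_\Omega\subset\cH$ consist of the bimodules whose composition factors lie in categories $\cH_\nu$ with $\nu\in\Omega$. The right action of the centre of $U(\fs)$ shows that $\cH_\Omega$ is a direct summand of $\cH$. Let $C$ be the set of simple objects of $\cH_\Omega$ with left annihilator $J$. It contains $Y$ and $Y'$, and it is finite by Lemma~\ref{LemPrim}(ii).

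A simple finite dimensional $\fs$-module is a tensor product of $\fs_i$-modules. By Lemma~\ref{LemVogan} and the finiteness of $C$, we can choose finite dimensional $\fs_i$-modules $E_i$ such that
\begin{equation}\label{EqPos}
[Z\otimes E_1\otimes\cdots\otimes E_r:Z']>0\qquad\text{for all }Z,Z'\in C.
\end{equation}
Let $F_i$ be the exact endofunctor of $\cH_\Omega$ given by $-\otimes E_i$ followed by projection. Tensoring with $E_i$ does not change the right action of $\fs_j$ for $j\ne i$, and $\Omega$ is a product set. Hence the $F_i$ commute, and their composite is $-\otimes E_1\otimes\cdots\otimes E_r$ followed by projection.

Set $m_i(Z',Z)=[F_iZ:Z']$ for $Z,Z'\in C$. The left annihilator of a composition factor of $F_iZ$ always contains that of $Z$. So a composition factor whose left annihilator strictly contains $J$ never contributes to $C$ when further functors are applied. It follows that products of the matrices $m_i$ compute the multiplicities for composites of the $F_i$. Thus the $m_i$ commute, and their product has positive entries by \eqref{EqPos}.

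In particular, there exist $Y=Y_0,Y_1,\dots,Y_r=Y'$ in $C$ with $m_i(Y_i,Y_{i-1})>0$. The $i$-th step changes only the $i$-th component of the right central character. Hence $Y_i\in\cH_{\nu^i}$, where
$$\nu^i=(\mu'_1,\dots,\mu'_i,\mu_{i+1},\dots,\mu_r).$$
Set $L_i=Y_i\otimes_{U(\fs)}\Delta(\nu^i)$, so that $L_0=L$ and $L_r=L'$. By construction, $Y_i$ is a composition factor of $Y_{i-1}\otimes E_i$. By Lemma~\ref{LemPF}, $Y_{i-1}$ is a composition factor of $Y_i\otimes E_i^{\otimes k}$ for some $k$. Lemma~\ref{LemTop} now gives $P_i(L_{i-1})=P_i(L_i)$.
\end{proof}

For $r=2$ the theorem, together with Lemma~\ref{LemPrim}(ii), can be restated as follows.

\begin{cor}\label{CorGraph}
Assume that $r=2$. Form the bipartite graph with vertex set $\Prim U(\fl_1)\amalg\Prim U(\fl_2)$ and an edge from $P_1(L)$ to $P_2(L)$ for each $L\in\Irr\cO$. Then $L\mapsto J(L)$ identifies its set of connected components with $\Prim U$. Each component is a finite complete bipartite graph, possibly with multiple edges.
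\end{cor}

\section{Simple classical Lie superalgebras outside the queer series}\label{SecBasic}

\subsection{Type I and $\mf{osp}(1|2n)$}
Let $\fg=\fg_{-1}\oplus\fg_\oa\oplus\fg_1$ be simple of type I. Letzter \cite{Let} proved that $J(L)=J(L')$ if and only if $L^{\fg_1}$ and $(L')^{\fg_1}$ have the same annihilator in $U(\fg_\oa)$. When the grading is inner, this is the case $r=1$ of Theorem~\ref{ThmLevi}. That case also covers $\mf{gl}(m|n)$ and $\mf{pe}(n)$.

For $\mf{osp}(1|2n)$, the primitive ideals were described by Musson \cite{Mu97} in terms of those for Lie algebras. The same paper gives the $\mf{sp}(2n)$-composition factors of the simple highest weight modules, and hence their orbits.

\subsection{Odd reflections}
In the remaining cases of this section, $\fg$ has a non-degenerate invariant form and $\fh=\fh_\oa$ is a Cartan subalgebra. We label a simple module by its {\bf shifted highest weight} $\xi=\la+\rho$, where the highest weight $\la$ and the Weyl vector $\rho$ refer to the same Borel subalgebra. Under the odd reflection in an isotropic simple root $\gamma$, the shifted highest weight of a fixed simple module changes by
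\begin{equation}\label{EqOdd}
\xi\;\mapsto\;\begin{cases}\xi&\text{if }(\xi,\gamma)\ne0,\\ \xi+\gamma&\text{if }(\xi,\gamma)=0,\end{cases}
\end{equation}
see \cite[Sections~1.4--1.5]{CW}.

\subsection{The case $\mf{osp}(M|2n)$}
Let $M\ge3$, with $M=2m$ or $M=2m+1$. We use the form with $(\delta_i,\delta_j)=-(\ep_i,\ep_j)=\delta_{ij}$ and $(\delta_i,\ep_j)=0$. Take the simple system consisting of $\delta_1-\delta_2,\dots,\delta_{n-1}-\delta_n,\delta_n-\ep_1$ and the standard simple roots of $\mf{so}(M)$. We write
$$\xi=(x\,|\,y)=\sum_{i=1}^nx_i\delta_i+\sum_{j=1}^my_j\ep_j$$
for a shifted highest weight, and $L_\xi$ for the simple module.

Define $(y'\,|\,x')$ by moving the letters $x_n,\dots,x_1$ of the word $x_1\cdots x_ny_1\cdots y_m$ in turn to the right, past all letters $y_j$. At each crossing apply the rule
\begin{equation}\label{EqR}
\mathsf r(a,b)=\begin{cases}(b,a)&\text{if }a+b\ne0,\\(b-1,a+1)&\text{if }a+b=0.\end{cases}
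\end{equation}
Set $\fk=\mf{sp}(2n)$ if $M$ is even, and $\fk=\mf{osp}(1|2n)$ if $M$ is odd. Let $L_{\mf{so}}(y)$ and $L_\fk(x')$ be the simple modules for $\mf{so}(M)$ and $\fk$ with shifted highest weights $y$ and $x'$. We put
$$p_1(\xi)=\bigl(x,\ \Ann L_{\mf{so}}(y)\bigr),\qquad p_2(\xi)=\bigl(y',\ \Ann L_\fk(x')\bigr).$$

\begin{thm}\label{ThmOsp}
Let $\xi,\eta\in\fh^\ast$. Then $J(L_\xi)=J(L_\eta)$ if and only if there exists $\theta\in\fh^\ast$ with
$$p_1(\theta)=p_1(\xi)\qquad\text{and}\qquad p_2(\theta)=p_2(\eta).$$
Furthermore, $\mO(L_\xi)=\mO(L_{\mf{so}}(y))\times\mO(L_\fk(x'))$.
\end{thm}
\begin{proof}
The simple roots of $\mf{so}(M)$ define a parabolic decomposition with $\fl_1=\fh+\mf{so}(M)\cong\mC^n\oplus\mf{so}(M)$. The ideal $P_1(L_\xi)$ carries the same information as $p_1(\xi)$.

Apply the odd reflections in $\delta_i-\ep_1,\dots,\delta_i-\ep_m$, for $i=n,\dots,1$ in turn. The resulting simple system consists of $\ep_1-\ep_2,\dots,\ep_{m-1}-\ep_m,\ep_m-\delta_1$ and the standard simple roots of $\fk$. The latter define a parabolic decomposition with $\fl_2=\fh+\fk\cong\mC^m\oplus\fk$. Since $(\xi,\delta_i-\ep_j)=x_i+y_j$, the rule \eqref{EqOdd} becomes \eqref{EqR}. So the new shifted highest weight is $\sum_jy'_j\ep_j+\sum_ix'_i\delta_i$, and $P_2(L_\xi)$ carries the same information as $p_2(\xi)$. Now apply Theorem~\ref{ThmLevi} and Lemma~\ref{LemOrbit}(ii), with $\fs_1=\mf{so}(M)$ and $\fs_2=\mf{sp}(2n)$.
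\end{proof}

The criterion is a finite one, since $\theta$ must lie in the orbit of $\xi$ under the Weyl group of $\mf{so}(M)$.

\begin{ex}\label{ExSix}
Let $\fg=\mf{osp}(5|4)$, and multiply all coordinates by $2$. For both $\mf{so}(5)$ and $\mf{osp}(1|4)$, the two left cells of size three in type $B_2$ give the fibres
$$\{(1,1),(-1,1),(1,-1)\}\qquad\text{and}\qquad\{(-1,3),(3,-1),(-1,-3)\}.$$
The rule \eqref{EqR} yields the following table.
$$\begin{array}{l|l}
(x\,|\,y)&(y'\,|\,x')\\\hline
(-1,-1\,|\,1,1)&(-1,-1\,|\,1,1)\\
(-1,-1\,|\,{-1},1)&(-1,-1\,|\,{-1},1)\\
(-1,-1\,|\,1,-1)&(-1,-3\,|\,{-1},3)\\
(-1,-3\,|\,{-1},3)&(-1,-1\,|\,1,-1)\\
(-1,-3\,|\,3,-1)&(-1,-3\,|\,3,-1)\\
(-1,-3\,|\,{-1},-3)&(-1,-3\,|\,{-1},-3)
\end{array}$$
These six modules are the edges of one component of the graph in Corollary~\ref{CorGraph}, so they form one fibre. Their weights are integral. For $\fg_\oa=\mf{so}(5)\oplus\mf{sp}(4)$, an integral fibre has $1$, $3$ or $9$ elements. So, in contrast with type I, no bijection between the integral weights of $\fg$ and of $\fg_\oa$ matches the fibres.
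\end{ex}

\subsection{The cases $D(2|1,\zeta)$, $G(3)$ and $F(3|1)$}
We use the simple systems of \cite[\S4.3]{CCC}. Each consists of the simple roots of an ideal $\fs_1$ of $\fg_\oa$ and one odd root $\gamma_1$. The complementary ideal $\fs_2\cong\mf{sl}(2)$ has positive root $\beta$. The data are as follows.
\begin{itemize}
\item For $D(2|1,\zeta)$, the ideal $\fs_1=\mf{sl}(2)\oplus\mf{sl}(2)$ has simple roots $2\ep_1,2\ep_2$, and $\beta=2\delta$. We set $\gamma_1=\delta-\ep_1-\ep_2$ and $\gamma_2=\delta-\ep_1+\ep_2$.
\item For $G(3)$, the ideal $\fs_1=G_2$ has simple roots $\ep_2-\ep_1,\ep_1$, and $\beta=2\delta$. We set $\gamma_1=\delta-\ep_1-\ep_2$, $\gamma_2=\delta-\ep_2$ and $\gamma_3=\delta-\ep_1$.
\item For $F(3|1)$, the ideal $\fs_1=\mf{so}(7)$ has simple roots $\ep_1-\ep_2,\ep_2-\ep_3,\ep_3$, and $\beta=\delta$. We let $\gamma_1,\dots,\gamma_4$ be $\frac12(\delta\pm\ep_1\pm\ep_2\pm\ep_3)$ with signs $(-,-,-)$, $(-,-,+)$, $(-,+,-)$ and $(-,+,+)$.
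\end{itemize}
Let $\phi$ be the bijection of $\fh^\ast$ obtained by applying \eqref{EqOdd} for $\gamma_1,\gamma_2,\dots$ in turn, and set $\xi^\star=\phi^{-1}s_\beta\phi(\xi)$. This is one of the star actions of \cite{CMa}. Write $\xi=x\delta+y$, with $y$ a weight of $\fs_1$, and put $p_1(\xi)=(x,\Ann L_{\fs_1}(y))$, again using shifted highest weights.

\begin{thm}\label{ThmExc}
Let $\xi,\eta\in\fh^\ast$.
\begin{enumerate}[(i)]
\item If the weights of $L_\eta$ are integral on $\beta^\vee$, then $J(L_\xi)=J(L_\eta)$ if and only if $p_1(\xi)=p_1(\eta)$.
\item Otherwise, $J(L_\xi)=J(L_\eta)$ if and only if $p_1(\xi)\in\{p_1(\eta),p_1(\eta^\star)\}$.
\item We have $\mO(L_\xi)=\mO(L_{\fs_1}(y))\times\mO_2$. The orbit $\mO_2\subset\fs_2^\ast$ is zero if the weights of $L_\xi$ are integral on $\beta^\vee$ and $(\phi(\xi),\beta^\vee)>0$, and it is regular otherwise.
\end{enumerate}
\end{thm}
\begin{proof}
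We take $\fl_1=\fh+\fs_1$. After the listed odd reflections, $\beta$ is a simple root for $D(2|1,\zeta)$ and $F(3|1)$, and $\beta/2$ is a simple root for $G(3)$. So we can take $\fl_2=\fh+\mf{sl}(2)$, respectively $\fl_2=\fh+\mf{osp}(1|2)$.

For $\mf{sl}(2)$ and $\mf{osp}(1|2)$, two different simple highest weight modules have the same annihilator precisely when their shifted highest weights are opposite and their weights are not integral on $\beta^\vee$. Hence the fibre of $P_2$ through $L_\eta$ is $\{L_\eta\}$ in case (i) and $\{L_\eta,L_{\eta^\star}\}$ in case (ii). Now apply Theorem~\ref{ThmLevi}. The condition in (iii) says that $L_\xi^{\fu_2^+}$ is finite dimensional, so (iii) follows from Lemma~\ref{LemOrbit}(ii).
\end{proof}

\section{The queer Lie superalgebra}\label{SecQ}

Let $\fg=\fq(n)$, so that $\fg_\oa=\mf{gl}(n)$ and $\fs=\mf{sl}(n)$. With respect to the standard Borel subalgebra, $\Irr\cO$ consists of the modules $L(\la)$ of highest weight $\la=(\la_1,\dots,\la_n)\in\mC^n$. We write $J(\la)=J(L(\la))$, and regard $\la$ as a word in the alphabet $\mC$.

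\subsection{Words and tableaux}
We order each coset $c\in\mC/\mZ$ by setting $x>y$ if $x-y\in\mZ_{>0}$. We write
$$x\succ y\qquad\text{if}\qquad x>y\quad\text{or}\quad x=y=0.$$
A {\bf descent} of a word $\la$ is an index $i$ with $\la_i\succ\la_{i+1}$. As usual, a descent of a standard tableau is an entry $i$ such that $i+1$ lies in a lower row. We write $f^\sigma$ for the number of standard tableaux of shape $\sigma$. For $\fq(n)$, the involution $\mathsf r$ in \eqref{EqR} is the star action of Gorelik and Grantcharov \cite{GG}.

\begin{df}
Let $\equiv$ be the congruence on words generated by the relation
\begin{enumerate}
\item[(R0)] $(x,y)\equiv\mathsf r(x,y)$, if $x-y\notin\mZ$,
\end{enumerate}
and the following relations, in each of which all letters lie in one coset:
\begin{enumerate}
\item[(R1)] $(x,y,z)\equiv(x,z,y)$, if $x\not\succ y\succ z$, $x\succ z$ and $y+z\ne0$;
\item[(R2)] $(x,y,z)\equiv(y,x,z)$, if $x\not\succ y\succ z$, $x\not\succ z$ and $x+y\ne0$;
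\item[(R3)] $(x,a,-a)\equiv(x,-a-1,a+1)$, if $a\in\frac12\mZ_{>0}$ and $|x|\le a$;
\item[(R4)] $(-a-1,a+1,x)\equiv(a,-a,x)$, if $a\in\frac12\mZ_{>0}$ and $|x|\le a$;
\item[(R5)] $(-1,1,0)\equiv(0,-1,1)$.
\end{enumerate}
\end{df}

In (R1)--(R5), the left-hand side has descent set $\{2\}$ and the right-hand side has descent set $\{1\}$.

A {\bf column} in a coset $c$ is a word $C=(x_1\succ\cdots\succ x_k)$ with letters in $c$. We attach to it two columns $C^+$ and $C^-$. If $c\ne-c$, we set $C^\pm=C$. If $c=\mZ$ or $c=\frac12+\mZ$, let $a_1\le\cdots\le a_s$ list the zeros of $C$, with multiplicity, and the positive $a$ for which both $a$ and $-a$ occur in $C$. Set $t_0=0$. Let $t_j$ be the least element of $c$ which exceeds the real numbers $a_j$ and $t_{j-1}$, and for which neither $t_j$ nor $-t_j$ occurs in $C$. Then $C^+$ is obtained from $C$ by replacing each $a_j$ by $t_j$, and $C^-$ by replacing each $-a_j$ by $-t_j$. In both cases the letters are then put in decreasing order.

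\begin{df}
A {\bf tableau} in $c$ is a sequence of columns $C_1,\dots,C_l$ in $c$, of weakly decreasing lengths, such that the $k$-th letter of $C_j^-$ is at least the $k$-th letter of $C_{j+1}^+$ whenever both exist. Its shape is the partition with these column lengths, and its {\bf reading} is the word $C_l\cdots C_2C_1$.

A {\bf multitableau} of size $n$ is a family $(T_c)_{c\in\mC/\mZ}$ of tableaux, with $T_c$ in $c$ and with $n$ boxes in total. We fix a total order on $\mC/\mZ$. The reading of $(T_c)$ is the concatenation of the readings of the $T_c$ in this order.
\end{df}

For $c\ne-c$ these are semistandard tableaux for the reversed order. For $c=\mZ$ and $c=\frac12+\mZ$ they are the orthogonal and symplectic tableaux of \cite{KN} in infinite rank, in the form given in \cite{Le03,Le02}.

\subsection{Classification}

\begin{thm}\label{ThmQ}
Let $\la,\la'\in\mC^n$.
\begin{enumerate}[(i)]
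\item We have $J(\la)=J(\la')$ if and only if $\la\equiv\la'$.
\item The word $\la$ is congruent to the reading of exactly one multitableau $P(\la)$. The assignment $J(\la)\mapsto P(\la)$ is a bijection from $\Prim U(\fq(n))$ to the set of multitableaux of size $n$.
\item Let the tableaux in $P(\la)$ have shapes $\sigma^c$ and sizes $n_c$. Then $\mO(L(\la))$ has Jordan type $\sum_c\sigma^c$, where partitions are added row by row. The number of weights with annihilator $J(\la)$ is $n!\prod_c(f^{\sigma^c}/n_c!)$.
\end{enumerate}
\end{thm}

We will show that each congruence class lies in a fibre, and then that the two have the same size. The next three subsections prepare this.

\subsection{Congruence classes}

\begin{lem}\label{LemComb}
Let $\la$ be a word of length $n$ with letters in one coset $c$. Its congruence class contains the reading of exactly one tableau. If that tableau has shape $\sigma$, there is a bijection, preserving descent sets, from the class to the standard tableaux of shape $\sigma$.
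\end{lem}
\begin{proof}
If $c\ne-c$, only (R1) and (R2) apply. They are Knuth's relations, and the claim is the Robinson--Schensted correspondence.

Let $c=\mZ$, respectively $c=\frac12+\mZ$. The set $B=\{x\in c:|x|\le N\}$ is the crystal of the vector representation of $\mf{so}(2N+1)$, respectively $\mf{sp}(2N)$, in which each raising operator increases a letter by one. Words are vertices of tensor powers of $B$, in Kashiwara's convention. We use the following facts from \cite{KN,Le02,Le03}, for $N>n$. In those papers the letters of $B$, taken in decreasing order, are named $1,2,\dots,\bar2,\bar1$.
\begin{enumerate}[(a)]
\item The words $(x,y)$ with $x\succ y$ form a union of connected components of $B^{\otimes2}$. Hence descent sets are constant on the components of $B^{\otimes n}$.
\item For a partition $\sigma$ of $n$, the readings of the tableaux of shape $\sigma$ for which all $C_j^\pm$ have letters in $B$ form a component of highest weight $\sigma$.
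\item The isomorphism between the two components of $B^{\otimes3}$ of highest weight $(2,1)$ is given by (R1)--(R5).
\end{enumerate}

Choose $N>n+\max_i|\la_i|$, and let $\kappa$ be the highest weight word in the component of $\la$. Every prefix of $\kappa$ is a highest weight word, so $\kappa$ involves only the $n$ largest and the $n$ smallest letters of $B$. Since $\kappa$ is obtained from $\la$ by increasing letters, the $n$ smallest do not occur. So $\kappa$ is a lattice word in the largest letters, whose content is a partition $\sigma$ of $n$.

The highest weight words of weight $\sigma$ in $B^{\otimes n}$ are the $f^\sigma$ lattice words of this content. Their letters are positive, so only Knuth's relations apply to them. They form one congruence class, and their descent sets are those of the standard tableaux of shape $\sigma$.

Consider a word in one of the corresponding $f^\sigma$ components, and a factor of length three with exactly one descent. This factor is connected in $B^{\otimes3}$ to a factor of a lattice word, so it lies in a component of highest weight $(2,1)$. By (c), applying a relation at a given position commutes with the crystal operators on these $f^\sigma$ components. Hence the class of $\la$ consists of the images of $\la$ under the isomorphisms from its component to each of them. The lemma follows from (a) and (b), since $N$ can be taken arbitrarily large.
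\end{proof}

\subsection{The subalgebras $\mf{sq}(n)$ and $\fq(2)$}
Let $\mf{sq}(n)\subset\fq(n)$ be the kernel of the odd trace. It is an ideal of codimension $(0|1)$.

\begin{lem}\label{LemSq}
All $\mf{sq}(n)$-composition factors of $L(\la)$ are isomorphic to one simple module $\bar L(\la)$. The map $\la\mapsto\bar L(\la)$ is a bijection onto the simple objects of category $\cO$ for $\mf{sq}(n)$. We have $J(\la)\subset J(\la')$ if and only if $\Ann\bar L(\la)\subset\Ann\bar L(\la')$.
\end{lem}
\begin{proof}
Take an odd element $D\notin\mf{sq}(n)$ and a simple $\mf{sq}(n)$-submodule $\bar L$ of $L(\la)$. Then $L(\la)=\bar L+D\bar L$, and $D$ induces an odd surjective homomorphism $\bar L\to L(\la)/\bar L$. This proves the first claim, and shows that $\la$ is the highest weight of $\bar L$. Every simple object for $\mf{sq}(n)$ embeds in a simple quotient of the induced $\fq(n)$-module, so we have a bijection.

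Restriction of bimodules from $\fq(n)$ to $\mf{sq}(n)$ is exact, and commutes with $-\otimes E$ and with the equivalences $\cH_\mu\simeq\cO_\mu$. By the above, the condition in Lemma~\ref{LemVogan} therefore holds for the bimodules of $L(\la)$ and $L(\la')$ if and only if it holds for those of $\bar L(\la)$ and $\bar L(\la')$.
\end{proof}

The next lemma is known, see \cite{Ma}.

\begin{lem}\label{LemQ2}
The $\fq(2)$-module $L(x,y)$ is finite dimensional if and only if $x\succ y$, and in that case $J(\mathsf r(x,y))\subset J(x,y)$. If $x-y\notin\mZ$, then $J(\mathsf r(x,y))=J(x,y)$.
\end{lem}
\begin{proof}
By Lemma~\ref{LemSq} we can work with $\mf{sq}(2)$. Its odd part is a copy of $\mf{sl}(2)$, with bracket $[A,B]=\mathrm{tr}(AB)\,\mathrm{Id}$. The central element $\mathrm{Id}$ acts by $x+y$.

If $x+y=0$, the odd part generates a nilpotent ideal in $U(\mf{sq}(2))/(\mathrm{Id})$. So $\bar L(x,y)$ is the simple $\mf{sl}(2)$-module of highest weight $k=2x$.

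If $x+y\ne0$, the odd part generates a Clifford algebra $\mathrm{Cl}_3$, on which $\mf{sl}(2)$ acts by inner derivations. Hence $U(\mf{sq}(2))/(\mathrm{Id}-x-y)\cong\mathrm{Cl}_3\otimes U(\mf{sl}(2))$. The simple $\mathrm{Cl}_3$-module has $\mf{sl}(2)$-weights $\pm1$. So $\bar L(x,y)$ is its tensor product with the simple $\mf{sl}(2)$-module of highest weight $k=x-y-1$.

In both cases $\mathsf r$ corresponds to $k\mapsto-k-2$, and the claims follow from those for $\mf{sl}(2)$.
\end{proof}

Let $u,v,w$ be words of lengths $i,j,k$. The outer tensor product of $L(u)$, $L(v)$ and $L(w)$ is a direct sum of copies of the simple module of highest weight $uvw$ for the Levi subalgebra $\fq(i)\oplus\fq(j)\oplus\fq(k)$. Its annihilator is generated by $J(u)$, $J(v)$ and $J(w)$. Lemma~\ref{LemInd} thus gives
\begin{equation}\label{EqConcat}
J(v)\subset J(v')\quad\Longrightarrow\quad J(uvw)\subset J(uv'w).
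\end{equation}

Call a module {\bf $i$-finite} if the copy of $\mf{sl}(2)$ for the $i$-th simple root acts locally finitely on it. The vectors which are finite under this subalgebra form a $\fg$-submodule. So $L(\la)$ is $i$-finite if and only if its highest weight space generates a finite dimensional module over the corresponding $\fq(2)$. By Lemma~\ref{LemQ2},
\begin{equation}\label{EqTau}
L(\la)\text{ is $i$-finite}\quad\Longleftrightarrow\quad i\text{ is a descent of }\la.
\end{equation}

\subsection{Right annihilators}
Call a word {\bf sorted} if the cosets of its letters appear in weakly increasing order. Fix a sorted word $\la\in\mC^n$, with $n_c$ letters in the coset $c$. Choose a regular dominant $\mu\in\la|_\ft+Q$. Its integral Weyl group is the standard Young subgroup $S=\prod_c\mf S_{n_c}$.

A {\bf standard multitableau} is a family of standard tableaux, one for each $c$, in which the tableau for $c$ is filled with the positions of the letters of $\la$ lying in $c$. Its shape is the family of the shapes, and its descents are those of its members.

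For $w\in S$, let $L_\fs(w\cdot\mu)$ be the simple $\fs$-module of highest weight $w\cdot\mu$, and let $I(w)$ be its annihilator. We need the following facts for $\mf{sl}(n)$. See \cite[Kapitel~5--7]{Ja} and \cite{Jo78}, and \cite{BV} for the orbits.
\begin{enumerate}[(A)]
\item The simple Harish-Chandra bimodules with central character $\chi_\mu$ on both sides and with adjoint weights in $Q$ are the $X_w=\cL(\Delta(\mu),L_\fs(w\cdot\mu))$, for $w\in S$. We have $\LAnn X_w=I(w)$ and $\RAnn X_w=I(w^{-1})$.
\item The Robinson--Schensted correspondence, followed by transposition, identifies the set $\{I(w):w\in S\}$ with the set of standard multitableaux. The map $w\mapsto(I(w),I(w^{-1}))$ is a bijection from $S$ onto the pairs of equal shape.
\item The module $L_\fs(w\cdot\mu)$ is $i$-finite if and only if $i$ is a descent of $I(w^{-1})$. If $I(w^{-1})$ has shape $(\tau^c)$, the orbit of this module has Jordan type $\sum_c\tau^c$.
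\end{enumerate}

\begin{prop}\label{PropFibre}
Let $\Phi$ be the set of sorted words $\kappa$ with $J(\kappa)=J(\la)$. There is a shape $(\tau^c)$ and a bijection, preserving descent sets, from $\Phi$ to the standard multitableaux of that shape. The orbit $\mO(L(\la))$ has Jordan type $\sum_c\tau^c$.
\end{prop}
\begin{proof}
Set $J=J(\la)$ and $d=\GK U/J$. The ideal $J$ determines which central characters of $\mf{gl}(n)$ occur in $L(\la)$. It therefore determines the numbers $n_c$ and the sum of the letters. Hence $\Phi\subset\la+Q$, where we identify $Q$ with the integer vectors of sum zero. For $\kappa\in\la+Q$, the simple bimodule $Y_\kappa=\cL(\Delta(\mu),L(\kappa))$ has adjoint weights in $Q$. The bijection will be $\kappa\mapsto\RAnn Y_\kappa$.

{\em Descents and orbits.} Let $M$ be a simple $\fs$-submodule of $L(\kappa)$. Then $L(\kappa)$ is a quotient of $M$ tensored with a finite dimensional module. The translation principle, applied to $M$, gives $w\in S$ such that each of the $\fs$-modules $L(\kappa)$ and $L_\fs(w\cdot\mu)$ is a subquotient of the other one tensored with a finite dimensional module. So they have the same orbit, and they are $i$-finite for the same $i$. The functor $\cL(\Delta(\mu),-)$ is exact, and $\cL(\Delta(\mu),V\otimes M')$ is a direct sum of copies of $\cL(\Delta(\mu),M')$ as a right module, for finite dimensional $V$. Thus $\RAnn Y_\kappa=\RAnn X_w=I(w^{-1})$. By (C) and \eqref{EqTau}, this standard multitableau has the same descents as $\kappa$, and its shape gives the orbit as stated.

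Set $Y=Y_\la$, $I=\RAnn Y$ and $A=U(\fs)/I$. Let $(\tau^c)$ be the shape of $I$.

{\em The shape is constant on $\Phi$.} Take $\kappa\in\Phi$, and set $Y'=Y_\kappa$ and $I'=\RAnn Y'$. By Lemma~\ref{LemVogan}, $Y'$ is a composition factor of $Y\otimes E=Y\otimes_A(A\otimes E)$ for a simple $E$. The weights of $E$ must lie in $Q$. By right exactness, $Y'$ is a composition factor of $Y\otimes_AX$ for some composition factor $X$ of the $U(\fs)$-bimodule $A\otimes E$. We have $\LAnn X\supset I$ and $\RAnn X\subset I'$. By \eqref{EqLR}, applied to $Y$, $X$ and $Y'$,
$$d\;\ge\;\GK U(\fs)/\LAnn X\;=\;\GK U(\fs)/\RAnn X\;\ge\;d.$$
By Lemma~\ref{LemPrim}(i), both inclusions are equalities. By (A) and (B), $I$ and $I'$ have the same shape.

{\em Injectivity.} Assume moreover that $I'=I$. A minimal non-zero ideal $K$ of the prime algebra $A$ is a simple bimodule with adjoint weights in $Q$ and with both annihilators equal to $I$. By (A) and (B) there is only one such bimodule, so $X\cong K$. The kernel of the multiplication map $Y\otimes_AK\to Y$ is annihilated by $K$ on the right. Indeed, if $\sum_jy_jk_j=0$, then $(\sum_jy_j\otimes k_j)k=\sum_jy_jk_j\otimes k=0$ for $k\in K$. Since $Y'K\ne0$, the composition factor $Y'$ must be $Y$, so $\kappa=\la$. This argument applies with any element of $\Phi$ in the place of $\la$.

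{\em Surjectivity.} Let $I'$ have the same shape as $I$, and let $X$ be the bimodule in (A) with annihilators $I$ and $I'$. It is a quotient of $A\otimes E$ for any simple adjoint submodule $E\subset X$. Choose a finite dimensional adjoint submodule $V\subset Y$ with $Y=U(\fs)V$. As in the proof of Lemma~\ref{LemVogan}, with left and right interchanged, $A$ embeds in the $U(\fs)$-bimodule $V^\ast\otimes Y$, whose right action is on $Y$ alone. So $X$ is a subquotient of $V^\ast\otimes Y\otimes E$. It is then a subquotient of $V^\ast\otimes Y'$ for some composition factor $Y'$ of $Y\otimes E$ in $\cH$.

We have $\LAnn Y'\supset J$ and $\RAnn Y'\subset I'$. Since $\GK U(\fs)/I'=d$, both inclusions are equalities, by \eqref{EqLR} and Lemma~\ref{LemPrim}(i). In particular $Y'\in\cH_\mu$. Its adjoint weights lie in $Q$, so $Y'=Y_\kappa$ for some $\kappa\in\la+Q$. This $\kappa$ belongs to $\Phi$ and is mapped to $I'$.
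\end{proof}

\subsection{Proof of the classification}

\begin{lem}\label{LemRel}
If $\la\equiv\la'$, then $J(\la)=J(\la')$.
\end{lem}
\begin{proof}
By \eqref{EqConcat} it suffices to treat the defining relations. Relation (R0) is covered by Lemma~\ref{LemQ2}.

Fix a coset, and let $D_i$ be the set of words of length three in this coset with descent set $\{i\}$. Only the shape $(2,1)$ has standard tableaux with descent set $\{1\}$ or $\{2\}$, and it has one of each. By Proposition~\ref{PropFibre}, all words in $D_1\cup D_2$ have the same orbit, and equality of annihilators defines a bijection between $D_1$ and $D_2$.

The two sides of each of (R1)--(R4) differ by applying $\mathsf r$ to two adjacent letters, which form a descent on one of the sides. By Lemma~\ref{LemQ2} and \eqref{EqConcat}, one of the two annihilators contains the other. As the orbits agree, the annihilators are equal by Lemmas~\ref{LemOrbit}(i) and~\ref{LemPrim}(i).

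It remains to treat (R5). Suppose that $(x,y,z)\in D_2$ is not the left-hand side of (R1) or (R2). There are two cases.

{\bf Case 1}: $x\succ z$ and $y+z=0$. Here $y\ne0$, since otherwise $x\succ y$. So the word is $(x,a,-a)$ with $a$ positive and $|x|\le a$, as in (R3).

{\bf Case 2}: $x\not\succ z$ and $x+y=0$. The word is $(-b,b,z)$ with $b$ positive and $-b\le z<b$. If $z=-b$, it occurs in (R3). Otherwise $|z|\le b-1$. Then the word occurs in (R4) when $b\ne1$, and it is $(-1,1,0)$ when $b=1$.

Thus (R1)--(R4) give the partner in $D_1$ of every word in $D_2$ other than $(-1,1,0)$. The word $(0,-1,1)\in D_1$ is not a right-hand side of (R1)--(R4). So its partner is $(-1,1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmQ}]
By (R0), every word is congruent to a sorted word. Let $\la$ be sorted, and let $\Phi$ and $(\tau^c)$ be as in Proposition~\ref{PropFibre}. Let $\Psi$ be the set of words obtained from $\la$ by (R1)--(R5). It is the product of the congruence classes of the segments of $\la$ in the various cosets. By Lemma~\ref{LemComb}, $\Psi$ contains the reading of exactly one multitableau, say of shape $(\sigma^c)$. The same lemma gives a bijection, preserving descent sets, from $\Psi$ to the standard multitableaux of shape $(\sigma^c)$.

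By Lemma~\ref{LemRel} we have $\Psi\subset\Phi$. Fix $c$ and write $\sigma=\sigma^c$ and $\tau=\tau^c$. It follows that every descent set of a standard tableau of shape $\sigma$ also occurs for the shape $\tau$. Filling $\sigma$ row by row gives the descent set $\{\sigma_1,\sigma_1+\sigma_2,\dots\}$. A standard tableau of shape $\tau$ with this descent set yields a semistandard tableau of shape $\tau$ and content $\sigma$. So $\tau$ dominates $\sigma$. Transposition replaces descent sets by their complements, so in the same way $\tau^t$ dominates $\sigma^t$. Hence $\sigma=\tau$. Consequently
$$|\Psi|=\prod_cf^{\sigma^c}=|\Phi|,$$
and $\Psi=\Phi$.

So sorted words with the same annihilator are congruent. Together with Lemma~\ref{LemRel} this proves (i). Readings of multitableaux are sorted, so each fibre contains exactly one of them. This proves (ii), in view of Lemma~\ref{LemPrim}(ii). The Jordan type in (iii) is given by Proposition~\ref{PropFibre}. Finally, the cosets of the letters can be arranged in $n!/\prod_cn_c!$ ways. Relation (R0) gives bijections between the corresponding parts of the fibre, so each part has $|\Phi|$ elements.
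\end{proof}

\subsection{Consequences}
The simple Lie superalgebra $\mf{psq}(n)$, for $n\ge3$, is the quotient of $\mf{sq}(n)$ by the scalar matrices. Lemma~\ref{LemSq} and Theorem~\ref{ThmQ} give the following, which settles the last family of simple classical Lie superalgebras.

\begin{cor}
The primitive ideals of $U(\mf{sq}(n))$ are labelled by the multitableaux of size $n$, via $\Ann\bar L(\la)\mapsto P(\la)$. Those of $U(\mf{psq}(n))$ correspond to the multitableaux whose entries add up to zero.
\end{cor}

From Theorem~\ref{ThmQ}(iii) and Lemma~\ref{LemOrbit}(i) we obtain the growth of every simple highest weight module.

\begin{cor}
Let $\la\in\mC^n$, and let $h_1,\dots,h_l$ be the lengths of all the columns in $P(\la)$. Then
$$\GK L(\la)=\frac12\Bigl(n^2-\sum_{j=1}^lh_j^2\Bigr).$$
\end{cor}

\begin{ex}
\begin{enumerate}[(i)]
\item The multitableau $P(\la)$ is a single column when $\la_1\succ\cdots\succ\la_n$. These are the highest weights of the finite dimensional simple modules.
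\item It is a single row when $\la_1\le\cdots\le\la_n$ and $0$ occurs at most once. This is the list in \cite[\S4.3.2]{CCC} of integral weights whose projective cover is injective.
\item For $\fq(4)$, the fibre through $(1,-1,1,-1)$ also contains $(1,-1,-2,2)$ and $(-2,2,1,-1)$, and nothing else. The tableau has columns $(2,1,-1)$ and $(-2)$. So the orbit is the minimal one and the three modules have Gelfand--Kirillov dimension $3$.
\end{enumerate}
\end{ex}

\begin{rem}
The two sides of (R5) do not differ by one application of $\mathsf r$. Each of them is obtained by applying $\mathsf r$ to $(0,0,0)$, whose annihilator is strictly larger. Since they form a whole fibre, the fibres for $\fq(n)$ are in general not connected under the star action.
\end{rem}

\end{document}
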